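# Sacks's embedding conjecture for the Turing degrees is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sacks conjectured in 1963 that every locally countable partial order of size continuum embeds into the Turing degrees. He proved this under the continuum hypothesis. We construct a model of ZFC in which the conjecture fails for an explicit order of height three. In the same model, the Turing degrees with one incomparable point added do not embed into the Turing degrees. No large cardinals are used. We also prove in ZFC that every locally countable partial order of size at most the dominating number embeds.

## 1. Introduction

A partial order is *locally countable* if every element has only countably many predecessors. The order $\mathcal D$ of Turing degrees is locally countable and has size $\mathfrak c=2^{\aleph_0}$. Sacks [9] conjectured that these are the only restrictions on its suborders. See [10] for the history.

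**Sacks's conjecture.** Every locally countable partial order of size at most $\mathfrak c$ embeds into $\mathcal D$.

We regard an embedding of $P$ as a map $\pi$ from $P$ to the reals such that $p\le q\iff\pi(p)\le_T\pi(q)$.

### Previous results

- Sacks [8, 9] embedded every locally countable order of size at most $\aleph_1$. So the conjecture holds under the continuum hypothesis (CH). His method also works under Martin's axiom.
- Groszek and Slaman [1] showed that, consistently, some locally finite upper semilattice of size $\aleph_2\le\mathfrak c$ has no *join-preserving* embedding into $\mathcal D$. This does not exclude an order embedding.
- Kumar and Raghavan [5] and Higuchi and Lutz [4] proved the conjecture in ZFC for orders of height two.
- Higuchi and Lutz [4] showed that for height three it fails for *Borel* embeddings. It also fails in ZF if every set of reals has the perfect set property. They state the problem in ZFC as open.
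- Order dimension is monotone under embeddings, so it is a natural test of the conjecture. It was studied for $\mathcal D$ in [3, 5], and its Borel version was introduced by Raghavan and Xiao [7]. Classical dimension gives no obstruction [5]. The last question of [7] asks about the Borel analogue.

### New results

Let $H_2$ be the order with two disjoint levels: the points $x\in2^\omega$, and the countable sets $A\subseteq 2^\omega$, where $x<A$ iff $x\in A$. Obtain $H_3$ by adding a third level consisting of the finite families $\mathcal F$ of countable sets. Put $A<\mathcal F$ iff $A\in\mathcal F$, and $x<\mathcal F$ iff $x\in\bigcup\mathcal F$. Both orders are locally countable and have size $\mathfrak c$.

Recall that $\mathfrak d$ is the least size of a family of functions in $\omega^\omega$ such that every function is eventually dominated by a member of the family.

**Theorem A.** *Assume CH. There is a cardinal-preserving forcing extension in which $\mathfrak d=\aleph_1$, $\mathfrak c=\aleph_2$, and the following hold.*

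1. *For every embedding $\pi$ of $H_2$ into $\mathcal D$, every real is computable from a finite join of values of $\pi$.*
2. *$H_3$ does not embed into $\mathcal D$.*
3. *Every order embedding of $\mathcal D$ into itself has cofinal range. Hence $\mathcal D$ with one incomparable point added does not embed into $\mathcal D$.*

**Theorem B (ZFC).** *Every locally countable partial order of size at most $\mathfrak d$ embeds into $\mathcal D$. In particular, $\mathfrak d=\mathfrak c$ implies Sacks's conjecture.*

Since $\mathfrak d=\mathfrak c=\aleph_2$ holds in the Cohen model, we obtain:

**Corollary.** *If ZFC is consistent, then Sacks's conjecture is independent of ZFC, and of ZFC $+\ \mathfrak c=\aleph_2$.*

The counterexample $H_3$ has the least possible height and, in our model, the least possible size. In Section 7 we also answer the last question of [7].

### Method

Lutz and Siskind [6], building on Groszek and Slaman [2], proved a coding theorem for perfect sets. If $y$ computes every member of a countable dense subset of a perfect set, then every real is computable from $y$ and four members of that perfect set. This is the basis of [4]. It cannot be applied directly in ZFC, because a set of size $\mathfrak c$ need not contain a perfect set.

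In Section 2 we adapt their coding so that the four points can be chosen knowing only an upper bound for a certain function. In Sections 3 and 4 we construct a forcing after which *every* set of $\aleph_2$ reals contains enough of a perfect set to carry out this coding for ground-model reals. In Section 5 a self-referential use of the Sacks property takes us from ground-model reals to all reals.

As usual, $\Phi_e^y$ is the $e$-th partial function computable from $y$, and $\oplus$ is the Turing join.

## 2. Coding with four reals

This section is in ZFC. Let $Q=\{d_n:n\in\omega\}$ list the eventually zero elements of $2^\omega$ without repetition.

Call $\mathcal Z\subseteq(2^\omega)^4$ **large** if, for every $G_\delta$ set $Y\supseteq Q$ and every countable set $E$, it contains a quadruple of distinct points of $Y\setminus E$.

Given $r\in2^\omega$, let $s\in4^\omega$ be obtained by replacing each bit $0$ of $r$ by the word $0123$ and each bit $1$ by the word $0132$. Then $r\le_T s$, and any three consecutive terms of $s$ are distinct. Given also $n_0<n_1<\cdots$, define for $k\ge3$ and $i<4$
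$$t_k(i)=n_j,\quad\text{where $j\le k$ is largest with }s(j)=i .$$

For $h\in\omega^\omega$, call $(z_0,\dots,z_3)$ an **$(h,r)$-code** if there are $n_0<n_1<\cdots$ such that
$$z_i\restriction h(n_k)=d_{t_k(i)}\restriction h(n_k)\qquad(k\ge3,\ i<4).$$
Thus each $z_i$ follows a point of $Q$ for a long time. At step $k$, the real $z_{s(k)}$ starts to follow the new point $d_{n_k}$.

**Lemma 2.1.** *For all $h$ and $r$, the set of $(h,r)$-codes is large.*

*Proof.* Let $Y=\bigcap_k O_k\supseteq Q$, with the $O_k$ open and decreasing, and let $E\subseteq\{y_k:k\in\omega\}$. Put $n_k=k$ for $k\le3$. Choose $L_3\ge h(3)$ so that $d_0,\dots,d_3$ have distinct restrictions to $L_3$.

For $k\ge4$, choose $n_k>n_{k-1}$ so that $d_{n_k}$ extends $d_{t_{k-1}(s(k))}\restriction L_{k-1}$ and is not among $y_0,\dots,y_k$. Then choose $L_k>\max(L_{k-1},h(n_k))$ so that every real extending $d_{n_k}\restriction L_k$ lies in $O_k\setminus\{y_0,\dots,y_k\}$.

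For each $i$, the strings $d_{t_k(i)}\restriction L_k$ increase with $k$. Let $z_i$ be their union. The $z_i$ are distinct and form a code. Each $i$ occurs infinitely often in $s$, so $z_i\in Y\setminus E$. ∎

**Lemma 2.2.** *Let $\varphi:2^\omega\to2^\omega$ be continuous and one-to-one on $Q$. Suppose $\varphi(d_n)\le_T y$ for every $n$. Then there is $h_0\in\omega^\omega$ such that, whenever $h\ge h_0$ pointwise and $(z_0,\dots,z_3)$ is an $(h,r)$-code,*
$$r\le_T y\oplus\varphi(z_0)\oplus\dots\oplus\varphi(z_3).$$

*Proof.* Put $b_n=\varphi(d_n)$, and let $e_n$ be the least index with $\Phi^y_{e_n}=b_n$. For distinct reals $a,b$, let $\Delta(a,b)$ be the first position where they differ. Put
$$D(n)=\max\bigl(\{0\}\cup\{\Delta(b_j,b_{j'}):j<j'\le n\}\bigr).$$
Choose an increasing function $M>D$ such that, for all $j\le n$:

- **(a)** for each $e<e_j$ there is $x<M(n)$ at which $\Phi_e^y$ diverges or differs from $b_j$;
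- **(b)** for each $x\le D(n)$, the computation $\Phi^y_{e_j}(x)$ halts within $M(n)$ steps.

By uniform continuity, choose $h_0$ so that $z\restriction h_0(n)$ determines $\varphi(z)\restriction M(n)$.

Fix an $(h,r)$-code with $h\ge h_0$, witnessed by $(n_k)$, and put $a_i=\varphi(z_i)$. Then
$$a_i\restriction M(n_k)=b_{t_k(i)}\restriction M(n_k)\qquad(k\ge 3,\ i<4).\tag{1}$$
For $k\ge4$, let $m_k=\Delta(b_{n_k},b_{t_{k-1}(s(k))})$. This is at most $D(n_k)$, so (1) at $k$ gives
$$m_k=\Delta(a_{s(k)},b_{t_{k-1}(s(k))}).$$
Using (1) at $k-1$ as well, we obtain
$$M(n_{k-1})\le m_k\le D(n_k)<M(n_k).\tag{2}$$

Let $k\ge6$. We show how the oracle $y\oplus a_0\oplus\dots\oplus a_3$ computes $(s(k),m_k)$ uniformly from the two preceding pairs.

Let $i$ be either of the two elements of $\{0,1,2,3\}\setminus\{s(k-2),s(k-1)\}$, and put $t=t_{k-1}(i)$. Then $t\le n_{k-3}$. Search for the least $e$ such that
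$$\Phi_e^y(x)\text{ halts within $m_{k-1}$ steps with value }a_i(x),\quad\text{for all }x<m_{k-2}.$$
By (1) and (2), $a_i$ and $b_t$ agree below $m_{k-2}$. The index $e_t$ passes the test by (b), because $m_{k-2}\le D(n_{k-2})$ and $M(n_{k-2})\le m_{k-1}$. No smaller index passes, by (a), because $M(n_{k-3})\le m_{k-2}$. So the search returns $e_t$.

We can therefore compare $a_i$ with $b_{t_{k-1}(i)}$, bit by bit, for both values of $i$. One of these values is $s(k)$, and for it the first disagreement is at $m_k$. For the other we have $t_k(i)=t_{k-1}(i)$, so there is no disagreement below $M(n_k)$, which exceeds $m_k$. The earliest disagreement thus reveals $s(k)$ and $m_k$.

Starting from finitely many initial values, we compute $s$, and hence $r$. ∎

## 3. The forcing

In Sections 3–5 the ground model $V$ satisfies CH.

For $x\subseteq\omega_2\times\omega$ and $A\subseteq\omega_2$, the **trace** of $x$ on $A$ is $x|A=x\cap(A\times\omega)$. We identify subsets of $A\times\omega$ with points of the compact space $2^{A\times\omega}$, and write $+$ for symmetric difference. The **owner** of a nonempty set $v\subseteq\omega_2\times\omega$ is the least $\alpha$ such that $v$ meets $\{\alpha\}\times\omega$.

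**Definition.** A condition of $\mathbb P$ is a triple $p=(A_p,c_p,\Sigma_p)$ such that:

- $A_p\subseteq\omega_2$ is countable and $c_p\subseteq A_p\times\omega$;
- $\Sigma_p$ is a family of pairwise disjoint nonempty subsets of $A_p\times\omega$, called **switches**;
- every $\alpha\in A_p$ owns infinitely many switches.

Let $[p]=\{c_p+\bigcup S:S\subseteq\Sigma_p\}$, a compact subset of $2^{A_p\times\omega}$. Put $q\le p$ ($q$ is stronger) if
$$A_q\supseteq A_p,\qquad c_q|A_p\in[p],\qquad v|A_p\in\Sigma_p\cup\{\emptyset\}\ \text{ for all }v\in\Sigma_q .$$

The bits in a switch are flipped together, and a bit in no switch is decided. An extension may fix old switches, enlarge them on new coordinates, and add switches on new coordinates. It may not merge two old switches.

If $q\le p$, then $x|A_p\in[p]$ for every $x\in[q]$. It follows that $\le$ is transitive. Each switch of $p$ is the trace of at most one switch of $q$.

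For finite $F\subseteq\Sigma_p$ and $S\subseteq F$, put
$$p^{F,S}=\Bigl(A_p,\ c_p+\bigcup S,\ \Sigma_p\setminus F\Bigr)\le p .$$
For fixed $F$, these conditions are predense below $p$. Indeed, given $q\le p$, delete the finitely many switches of $q$ whose traces lie in $F$. The result extends both $q$ and some $p^{F,S}$.

Any new ordinal $\alpha$ can be added to a condition, with the switches $\{(\alpha,n)\}$ for $n\in\omega$. For a generic filter $G$, put
$$\Gamma=\bigcup_{p\in G}\Bigl(c_p\setminus\bigcup\Sigma_p\Bigr).$$
Compact sets and continuous maps from $V$ are reinterpreted in $V[G]$ in the usual way. Then
$$p\in G\implies\Gamma|A_p\in[p].$$
To see this, take finitely many positions in $A_p\times\omega$. Some $q\le p$ in $G$ decides them all, and on these positions $\Gamma$ agrees with $c_q|A_p\in[p]$. Now use that $[p]$ is closed.

The reals $\Gamma_\alpha=\{n:(\alpha,n)\in\Gamma\}$ are pairwise distinct. For suppose $\alpha<\beta$ lie in $A_p$. Take a switch $v$ owned by $\beta$, and $(\beta,n)\in v$. Then $(\alpha,n)\notin v$, so some $p^{F,S}$ decides these two bits differently.

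The next lemma is a version of the fusion argument for Silver forcing.

**Lemma 3.1.** *Let $p\in\mathbb P$, and let $D_n$ $(n\in\omega)$ be dense open sets. There are $q\le p$ and sets $F_n\subseteq\Sigma_q$ with $|F_n|\le n$ such that $q^{F_n,S}\in D_n$ for all $n$ and all $S\subseteq F_n$.*

*Proof.* For finite $F$, write $q\le_F p$ if $q\le p$, $F\subseteq\Sigma_p\cap\Sigma_q$, and $c_q$ agrees with $c_p$ on $\bigcup F$. This relation is transitive. It implies $q^{F,S}\le p^{F,S}$ for every $S\subseteq F$.

Suppose $r\le p^{F,S}$. The switches of $r$ are disjoint from $\bigcup F$, so
$$p'=\Bigl(A_r,\ c_r+\bigcup S,\ \Sigma_r\cup F\Bigr)$$
is a condition. It satisfies $p'\le_Fp$ and $(p')^{F,S}=r$. Given a dense open set $D$, apply this once for each $S\subseteq F$. We get $p''\le_Fp$ with $(p'')^{F,S}\in D$ for all $S\subseteq F$.

Start with $p_0=p$ and $F_0=\emptyset$. Choose $p_{n+1}\le_{F_n}p_n$ with $p_{n+1}^{F_n,S}\in D_n$ for all $S\subseteq F_n$. Obtain $F_{n+1}$ by adding to $F_n$ at most one switch of $p_{n+1}$. Write $A=\bigcup_nA_{p_n}$. By bookkeeping, arrange that:

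- for each $x\in A\times\omega$ there is $n$ such that $x\in A_{p_n}\times\omega$ and the switch of $p_n$ containing $x$, if there is one, belongs to $F_n$;
- each $\alpha\in A$ owns infinitely many members of $\bigcup_nF_n$.

By the first requirement, the $c_{p_n}$ converge pointwise to some $c$. By the second, $q=(A,c,\bigcup_nF_n)$ is a condition. Each switch of $q$ is a switch of all but finitely many $p_m$, and each $[p_n]$ is closed. Hence $q\le_{F_n}p_{n+1}$ for every $n$, and $q$ is as required. ∎

**Corollary 3.2.**

1. *(Sacks property.) For every $f:\omega\to V$ in $V[G]$ there is a sequence $(S_n)\in V$ with $f(n)\in S_n$ and $|S_n|\le2^n$. In particular, $\omega_1$ is preserved, and every member of $\omega^\omega$ in $V[G]$ is bounded pointwise by one in $V$.*
2. *If $p\Vdash\dot x\in2^\omega$, there are $q\le p$ and a continuous $f:[q]\to2^\omega$ such that $q\Vdash\dot x=f(\dot\Gamma|A_q)$.*

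*Proof.* Apply Lemma 3.1, letting $D_n$ consist of the conditions that decide the $n$-th value. For (1), collect the at most $2^n$ values decided by the conditions $q^{F_n,S}$. For (2), let $f(c_q+\bigcup T)(n)$ be the value decided by $q^{F_n,T\cap F_n}$. ∎

## 4. Gluing conditions along the binary tree

For sets of ordinals, $A<B$ means that every member of $A$ is below every member of $B$.

Consider a sequence $(p_\xi,f_\xi)_{\xi<\omega_2}$, where $p_\xi\in\mathbb P$ and $f_\xi:[p_\xi]\to2^\omega$ is continuous. Call it **homogeneous** if:

- $A_{p_\xi}=R\cup A_\xi$, where $R<A_\xi<A_\eta$ for $\xi<\eta$;
- there are order isomorphisms $\iota_\xi:A_{p_0}\to A_{p_\xi}$ carrying $(p_0,f_0)$ to $(p_\xi,f_\xi)$.

Here $\iota_\xi$ acts on subsets of $A_{p_0}\times\omega$ through the first coordinate. It fixes $R$ pointwise, and $f_\xi\circ\iota_\xi=f_0$.

Every sequence of length $\omega_2$ has a homogeneous subsequence of length $\omega_2$. Indeed, by CH and the $\Delta$-system lemma we may assume that the sets $A_{p_\xi}$ form a $\Delta$-system with root $R$. The sets $A_{p_\xi}\setminus R$ are disjoint, so at most $\aleph_1$ of them meet any bounded subset of $\omega_2$. We can therefore thin out to get the first property. By CH there are only $\aleph_1$ isomorphism types of pairs $(p,f)$, which gives the second.

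Fix a homogeneous sequence with $A_0\ne\emptyset$. Let $U$ be the set of switches of $p_0$ that meet $R\times\omega$. List the remaining switches without repetition as $v_0,v_1,\dots$. There are infinitely many of them because $A_0\neq\emptyset$.

Put $\xi_n=\omega_1+n$. We glue the conditions $p_{\xi_n}$ so that the $n$-th one runs along the branch $d_n$. Define
$$A^*=R\cup\bigcup_nA_{\xi_n},\qquad c^*=\bigcup_nc_{p_{\xi_n}},$$
$$u^*=\bigcup_n\iota_{\xi_n}u\quad(u\in U),\qquad v^*_\sigma=\bigcup\{\iota_{\xi_n}v_{|\sigma|}:\sigma\subset d_n\}\quad(\sigma\in2^{<\omega}).$$
Let $p^*=(A^*,c^*,\Sigma^*)$, where $\Sigma^*$ consists of all the sets $u^*$ and $v^*_\sigma$.

**Lemma 4.1.** *$p^*$ is a condition, and $p^*\le p_{\xi_n}$ for every $n$.*

*Proof.* The listed sets are nonempty and pairwise disjoint. On $A_{p_{\xi_n}}$, the trace of $c^*$ is $c_{p_{\xi_n}}$ and the trace of $u^*$ is $\iota_{\xi_n}u$. The trace of $v^*_\sigma$ is $\iota_{\xi_n}v_{|\sigma|}$ if $\sigma\subset d_n$, and is empty otherwise.

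It remains to check ownership. If $\alpha\in R$ owns $u$, then it owns $u^*$. Now let $\alpha\in A_0$ and $n\in\omega$. For all large $i$, the string $d_n\restriction i$ is not an initial segment of any $d_m$ with $m<n$. For such $i$, if $\alpha$ owns $v_i$, then $\iota_{\xi_n}(\alpha)$ owns $v^*_{d_n\restriction i}$. ∎

**Corollary 4.2.** *$\mathbb P$ preserves cardinals and forces $\mathfrak d=\aleph_1$ and $\mathfrak c=\aleph_2$.*

*Proof.* Given $\aleph_2$ distinct conditions, attach constant functions to them and pass to a homogeneous subsequence. Distinctness implies $A_0\ne\emptyset$. By Lemma 4.1, two of the conditions are compatible. So $\mathbb P$ is $\aleph_2$-c.c.

By Corollary 3.2(1), $\omega_1$ is also preserved and $\mathfrak d=\aleph_1$. The reals $\Gamma_\alpha$ show that $\mathfrak c\ge\aleph_2$. There are only $\aleph_2$ pairs $(q,f)$ as in Corollary 3.2(2), so $\mathfrak c\le\aleph_2$. ∎

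Every $x\in[p^*]$ has a unique representation
$$x=c^*+\bigcup_{u\in S}u^*+\bigcup_{\sigma\in T}v_\sigma^*,\qquad S\subseteq U,\ T\subseteq2^{<\omega}.$$
For $z\in2^\omega$, we read $x$ along the branch $z$ by setting
$$\psi(x,z)=c_{p_0}+\bigcup S+\bigcup\{v_i:z\restriction i\in T\}\ \in[p_0].$$
The map $\psi$ is continuous, $\psi(x,z)|R=x|R$, and
$$x|A_{p_{\xi_n}}=\iota_{\xi_n}\psi(x,d_n).\tag{3}$$

The next lemma is the key step. However $p^*$ has been extended, further copies of $p_0$ can still be attached along many branches. Their new coordinates lie below $A_{\omega_1}$, which allows them to take over ownership of switches.

**Lemma 4.3.** *For every $q\le p^*$ there are a $G_\delta$ set $Y\supseteq Q$ and a countable set $E$ with the following property. For any distinct $z_0,\dots,z_3\in Y\setminus E$, there are $\eta_0,\dots,\eta_3<\omega_1$ and a common extension $q'$ of $q,p_{\eta_0},\dots,p_{\eta_3}$ such that*
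$$x|A_{p_{\eta_j}}=\iota_{\eta_j}\psi(x|A^*,z_j)\qquad(x\in[q'],\ j<4).\tag{4}$$
*This identity also holds in $V[G]$.*

*Proof.* If $v^*_\sigma$ is the trace on $A^*$ of a switch of $q$, denote that switch by $w_\sigma$. Otherwise $w_\sigma$ is undefined.

*The set $Y$.* For $\alpha\in A_0$, let $N_\alpha$ be the set of $\sigma$ such that $\alpha$ owns $v_{|\sigma|}$, the switch $w_\sigma$ is defined, and the owner of $w_\sigma$ is at least $\min A_{\omega_1}$. Put
$$Y=\{z:\text{for every }\alpha\in A_0,\ z\restriction i\in N_\alpha\text{ for infinitely many }i\}.$$
This is a $G_\delta$ set.

To see that $d_n\in Y$, fix $\alpha\in A_0$ and put $\beta=\iota_{\xi_n}(\alpha)$. Let $w$ be any of the infinitely many switches of $q$ owned by $\beta$. Its trace on $A^*$ is a switch of $p^*$ owned by $\beta$. This trace must be $v_\sigma^*$ for some $\sigma\subset d_n$ such that $\alpha$ owns $v_{|\sigma|}$. Thus $w=w_\sigma$ and $\sigma\in N_\alpha$. Distinct switches $w$ give distinct strings $\sigma$.

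*The set $E$.* Call $\beta\in A_q$ *exposed* if there is a finite set $Z_\beta\subseteq2^\omega$ such that all but finitely many switches of $q$ owned by $\beta$ have the form $w_{z\restriction i}$ with $z\in Z_\beta$. Fix one such set for each exposed $\beta$, and let $E$ be their union.

Let $z_0,\dots,z_3\in Y\setminus E$ be distinct. Then
$$\text{each $\beta\in A_q$ owns infinitely many switches of $q$ not of the form }w_{z_j\restriction i}.\tag{5}$$
If $\beta$ is not exposed, this is immediate. If $\beta$ is exposed, it holds because each $z_j$ shares only finitely many initial segments with members of $Z_\beta$.

*The condition $q'$.* The set $A_q$ is countable, so we can choose distinct $\eta_j<\omega_1$ with $A_{\eta_j}\cap A_q=\emptyset$. Put
$$A_{q'}=A_q\cup\bigcup_{j<4}A_{\eta_j},\qquad c_{q'}=c_q\cup\bigcup_{j<4}\iota_{\eta_j}\psi(c_q|A^*,z_j).$$
The five sets forming $c_{q'}$ have the same trace on $R$. Let $\Sigma_{q'}=\{w':w\in\Sigma_q\}$, where
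$$w'=\begin{cases}
w\cup\bigcup_{j<4}\iota_{\eta_j}u&\text{if }w|A^*=u^*,\ u\in U,\\[2pt]
w\cup\bigcup\{\iota_{\eta_j}v_{|\sigma|}:\sigma\subset z_j\}&\text{if }w=w_\sigma,\\[2pt]
w&\text{if }w|A^*=\emptyset .
\end{cases}$$
These sets are pairwise disjoint, and $w'|A_q=w$. The trace of $w'$ on $A_{p_{\eta_j}}$ is $\iota_{\eta_j}u$ in the first case. It is $\iota_{\eta_j}v_{|\sigma|}$ in the second case if $\sigma\subset z_j$. Otherwise it is empty. So $q'$ extends $q$ and all the $p_{\eta_j}$, provided it is a condition.

*Ownership.* In the first case $w$ meets $R\times\omega$, and $R<A_{\eta_j}$, so $w'$ has the same owner as $w$. The owner can therefore change only for the switches $w_{z_j\restriction i}$. By (5), each $\beta\in A_q$ still owns infinitely many switches.

Now consider a new coordinate $\iota_{\eta_j}(\alpha)$, where $\alpha\in A_0$. Since $z_j\in Y$, there are infinitely many $\sigma\in N_\alpha$ that are initial segments of $z_j$ and of none of the other three reals. For each of them,
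$$w_\sigma'=w_\sigma\cup\iota_{\eta_j}v_{|\sigma|}.$$
The owner of $w_\sigma$ is at least $\min A_{\omega_1}$, and $A_{\eta_j}<A_{\omega_1}$. Hence $\iota_{\eta_j}(\alpha)$ owns $w'_\sigma$. So $q'$ is a condition.

*The identity.* Equation (4) holds for $x=c_{q'}$. Adding a switch $w'$ to $x$ adds $w'|A_{p_{\eta_j}}$ to both sides. So (4) holds on a dense subset of $[q']$, and by continuity on all of $[q']$. This argument also applies in $V[G]$. ∎

**Theorem 4.4.** *In $V[G]$, let $X\subseteq2^\omega$ have size $\aleph_2$. There is a continuous map $\varphi:2^\omega\to2^\omega$ such that:*

1. *$\varphi$ maps $Q$ one-to-one into $X$;*
2. *every $\mathcal Z\in V$ that is large in $V$ contains a quadruple $(z_0,\dots,z_3)$ with $\varphi(z_j)\in X$ for all $j<4$.*

*Proof.* Let $p$ force that $\dot x_\xi$ $(\xi<\omega_2)$ are distinct members of $\dot X$. It suffices to find an extension of $p$ that forces the conclusion.

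By Corollary 3.2(2), choose $p_\xi\le p$ and continuous $f_\xi$ with $p_\xi\Vdash\dot x_\xi=f_\xi(\dot\Gamma|A_{p_\xi})$. Passing to a subsequence, assume that $(p_\xi,f_\xi)_{\xi<\omega_2}$ is homogeneous. We have $A_0\ne\emptyset$. Otherwise all the pairs would be equal, and $p_0$ would force $\dot x_0=\dot x_1$.

Form $p^*\le p$ as above. Below $p^*$, let $\dot\varphi$ name the continuous map
$$z\mapsto f_0\bigl(\psi(\dot\Gamma|A^*,z)\bigr).$$
By (3), $p^*$ forces $\dot\varphi(d_n)=\dot x_{\xi_n}$ for all $n$. This gives the first assertion.

Let $\mathcal Z$ be large, and let $q\le p^*$. Take $Y$ and $E$ from Lemma 4.3, and choose $(z_0,\dots,z_3)\in\mathcal Z$ with distinct entries in $Y\setminus E$. By (4), the resulting $q'\le q$ forces
$$\dot\varphi(z_j)=f_{\eta_j}(\dot\Gamma|A_{p_{\eta_j}})=\dot x_{\eta_j}\in\dot X\qquad(j<4).$$
Since $q\le p^*$ was arbitrary, $p^*$ forces the second assertion. ∎

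## 5. Proof of Theorem A

Work in $V[G]$. The assertions about cardinals are Corollary 4.2.

**Part 1.** Let $\pi:H_2\to2^\omega$ be an embedding. Let $I$ be the set of reals computable from a finite join of values of $\pi$. We regard subsets of $\omega$, members of $\omega^\omega$, and sequences of finite objects as reals.

*Step 1: $I$ contains every real of $V$.*

Apply Theorem 4.4 to the image $X$ of the first level of $H_2$, obtaining $\varphi$. The set $A=\{x\in 2^\omega:\pi(x)\in\varphi[Q]\}$ is countable, so it is an element of the second level. The real $\pi(A)$ computes every $\varphi(d_n)$. Apply Lemma 2.2 to $\varphi$ and $\pi(A)$ to get $h_0$. By Corollary 3.2(1), choose $h\in V$ with $h\ge h_0$.

Let $r\in V\cap2^\omega$. By Lemma 2.1 in $V$ and Theorem 4.4, there is an $(h,r)$-code $(z_0,\dots,z_3)\in V$ with all $\varphi(z_j)\in X$. It remains a code in $V[G]$, with the same witness. Hence
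$$r\le_T\pi(A)\oplus\varphi(z_0)\oplus\dots\oplus\varphi(z_3),$$
and so $r\in I$.

*Step 2: $I$ is closed under the Turing jump.*

Let $a\in I$. Some $h\in V$ bounds the running time of $\Phi^a_n(n)$ for every $n$ for which this computation halts. Then $a'\le_Ta\oplus h$, and $h\in I$ by Step 1.

*Step 3: $I$ contains every real.*

Fix distinct points $x_n$ $(n\in\omega)$ of the first level. For $C\subseteq\omega$, let $y_C$ be the value of $\pi$ at the second-level element $\{x_n:n\in C\}$. Put $y=y_\omega$, and choose $e\in\omega^\omega$ with $\Phi^y_{e(n)}=\pi(x_n)$ for all $n$. The set
$$T_C=\{i:\Phi_i^y\text{ is total and }\Phi_i^y\le_Ty_C\}$$
is arithmetical in $y\oplus y_C$. So $T_C\in I$ by Step 2. Since $\pi$ is an embedding,
$$n\in C\iff e(n)\in T_C.\tag{6}$$
It is therefore enough to show that $e\in I$.

Put $N_k=k(k+1)/2$. By the Sacks property, there is a sequence $(S_k)\in V$ of finite subsets of $\omega^{<\omega}$ with
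$$e\restriction N_{k+1}\in S_k,\qquad|S_k|\le2^k .$$
By Step 1, this sequence belongs to $I$.

For $k\ge1$, the interval $[N_{k-1},N_k)$ has $k$ elements. Choose $C$ so that its $k$ bits on this interval encode the position of $e\restriction N_{k+1}$ in the lexicographic listing of $S_k$.

Then $T_C$ and $(S_k)$ together compute $e$, starting from the finite string $e\restriction N_1$. Given $e\restriction N_k$, use (6) to find $C\cap N_k$. The last $k$ of these bits identify $e\restriction N_{k+1}$ in $S_k$. Thus $e\in I$, and Part 1 is proved.

**Part 2.** Suppose $\pi$ embeds $H_3$, and fix a first-level point $x_*$. The points other than $x_*$, together with the countable sets omitting $x_*$, form a copy of $H_2$. By Part 1, $\pi(x_*)$ is computable from finitely many values of $\pi$ on this copy.

Replacing points by their singletons, we may assume that these values are $\pi(A_1),\dots,\pi(A_k)$, where $x_*\notin\bigcup_i A_i$. Put $\mathcal F=\{A_1,\dots,A_k\}$. Then $\pi(x_*)\le_T\pi(\mathcal F)$, although $x_*\not\le\mathcal F$. This is a contradiction.

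**Part 3.** Every locally countable order of height two and size $\mathfrak c$ embeds into $\mathcal D$ ([4, Theorem 1.1]; see also [5]). So there is an embedding of $H_2$.

Let $j:\mathcal D\to\mathcal D$ be an order embedding. Apply Part 1 to its composition with an embedding of $H_2$. Every degree is then below some
$$j(\mathbf a_1)\vee\dots\vee j(\mathbf a_k)\le j(\mathbf a_1\vee\dots\vee\mathbf a_k).$$
So the range of $j$ is cofinal. In particular, no degree is incomparable with every member of the range. ∎

## 6. Proof of Theorem B

We work in ZFC, with reals in $\omega^\omega$. As in the classical constructions of Kleene–Post, Spector and Sacks, each new real codes the reals below it up to finite error. We replace the usual new generic real by long pieces of fixed generic reals, and use an undominated function to choose their lengths. This use of $\mathfrak d$ resembles Ketonen's construction of P-points from $\mathfrak d=\mathfrak c$.

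A tuple of reals is *1-generic over $z$* if, for every $\Sigma^0_1(z)$ set $U$ of tuples, it either belongs to $U$ or has a neighbourhood disjoint from $U$. By the Baire category theorem, fix $g_0,g_1,\dots\in\omega^\omega$ such that each $\bar g_m=(g_0,\dots,g_m)$ is 1-generic.

Let $P$ be locally countable, and let ${\downarrow}F$ denote the downward closure of $F\subseteq P$. For a map $\pi$ and a finite set $F$, write $\pi_F=\bigoplus_{p\in F}\pi(p)$. If $D\subseteq P$ is downward closed, call $\pi:D\to\omega^\omega$ **good** if:

- **(G1)** $\pi(a)\le_T\pi(p)$ whenever $a\le p\in D$;
- **(G2)** $\pi(b)\not\le_T\pi_F$ whenever $F\subseteq D$ is finite and $b\in D\setminus{\downarrow}F$;
- **(G3)** every $\bar g_m$ is 1-generic over $\pi_F$, for every finite $F\subseteq D$.

Good maps are embeddings. The empty map is good, and the union of a chain of good maps is good.

**Lemma 6.1.** *If $\pi:D\to\omega^\omega$ is good, $|D|<\mathfrak d$, and $a_0\in P\setminus D$, then $\pi$ extends to a good map on $D\cup{\downarrow}\{a_0\}$.*

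Theorem B follows by recursion along an enumeration of $P$ in order type $|P|\le\mathfrak d$. Each step adds only countably many elements, so every proper stage has domain of size less than $\mathfrak d$.

*Proof of Lemma 6.1.* List ${\downarrow}\{a_0\}$ without repetition as $a_0,a_1,\dots$. The list may be finite. Put
$$K_j=\{a_i:i\le j\},\qquad B_j=K_j\setminus D,\qquad B=\bigcup_jB_j .$$
For a tuple $y\in(\omega^\omega)^{B_j}$, we also write $y(a)=\pi(a)$ when $a\in D$. Let $(n)_i$ be the exponent of the $i$-th prime in $n+1$. Call $y$ *$j$-correct at* $x\in\omega$ if
$$\bigl(y(p)(x)\bigr)_i=y(a_i)(x)\quad\text{whenever }p\in B_j,\ a_i\in K_j,\ a_i<p.\tag{7}$$
The following observation will be used several times.

> $(*)$ A solution of (7) at $x$ on a downward closed subset of $B_j$ can be extended to $B_j$ one element at a time, working upwards. There are infinitely many choices at each element.

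In particular, the set of solutions in $\omega^{B_j}$ at $x$ is infinite. It is decidable from $\pi_{K_j\cap D}$, uniformly in $x$. Let $\lambda_j(x,n)$ be its $n$-th member in a fixed effective listing of $\omega^{B_j}$.

Given $0=L_0<L_1<\cdots$, extend $\pi$ to $B$ as follows. For $L_j\le x<L_{j+1}$, put
$$\bigl(\pi(p)(x)\bigr)_{p\in B_j}=\lambda_j(x,g_j(x)),\qquad\pi(p)(x)=0\ \text{ for }p\in B\setminus B_j .$$
Then $\pi\restriction B_j$ is $j$-correct at every $x\ge L_j$. This gives (G1).

Let $Y_j$ be the set of $y\in(\omega^\omega)^{B_j}$ that agree with $\pi$ at all positions below $L_{j+1}$ and are $j$-correct at every $x\ge L_{j+1}$. Note that $\pi\restriction B_j\in Y_j$.

A *requirement* is a pair $(m,U)$, where
$$U\subseteq(\omega^\omega)^{B_m}\times(\omega^\omega)^{m+1}$$
is $\Sigma^0_1(\pi_F)$ for some finite $F\subseteq D$. There are fewer than $\mathfrak d$ requirements.

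**Claim.** The sequence $(L_j)$ can be chosen so that, for every requirement $(m,U)$, one of the following holds:

1. $(\pi\restriction B_m,\bar g_m)\in U$;
2. for some $j>m$, we have $(y\restriction B_m,\bar h)\notin U$ whenever $y\in Y_j$ and $\bar h$ agrees with $\bar g_m$ below $L_{j+1}$.

*Proof of the claim.* Fix a requirement, a number $j>m$, and $0=L_0<\dots<L_j$. These numbers determine $\pi$ below $L_j$. For $g\in\omega^\omega$, let $\theta(g)\in(\omega^\omega)^{B_j}$ agree with $\pi$ below $L_j$ and take the values $\lambda_j(x,g(x))$ at each $x\ge L_j$. The set
$$U'=\{(h_0,\dots,h_j):(\theta(h_j)\restriction B_m,h_0,\dots,h_m)\in U\}$$
is $\Sigma^0_1$ in a finite join of values of $\pi\restriction D$. By (G3) for $D$, there is $N$ such that the set of tuples agreeing with $\bar g_j$ below $N$ is either contained in $U'$ or disjoint from it.

Every $y\in Y_j$ equals $\theta(g)$ for some $g$ agreeing with $g_j$ below $L_{j+1}$. So if $L_{j+1}\ge N$, one of the two alternatives holds.

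Let $f(n)$ be the maximum of $n$ and of the numbers $N$ associated with the finitely many sequences $0=L_0<\dots<L_j\le n$ with $j>m$. The function $f$ is nondecreasing. The requirement is met if $L_{j+1}\ge f(L_j)$ for some $j>m$. If there is no such $j$, then for all large $j$,
$$L_j\le f^{j}(L_{m+1})\le f^j(j),$$
where $f^j$ is the $j$-th iterate.

There are fewer than $\mathfrak d$ functions $j\mapsto f^j(j)$, one for each requirement. Choose $(L_j)$ not eventually dominated by any of them. This proves the claim.

*Verification of (G3).* Let $F\subseteq D\cup B$ be finite, and take $m$ with $F\cap B\subseteq B_m$. Every $\Sigma^0_1(\pi_F)$ subset of $(\omega^\omega)^{m+1}$ is the section of some requirement at $\pi\restriction B_m$. The claim, with $y=\pi\restriction B_j$, shows that $\bar g_m$ is 1-generic over $\pi_F$. This holds for all large $m$, and hence for all $m$.

*Verification of (G2).* Suppose $\Phi_e^{\pi_F}=\pi(b)$, where $F\subseteq D\cup B$ is finite and $b\notin{\downarrow}F$. Take $m$ with $(F\cup\{b\})\cap B\subseteq B_m$, and consider the requirement
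$$U=\{(y,\bar h):\text{for some }x,\ \Phi_e^{y_F}(x)\text{ halts with a value other than }y(b)(x)\}.$$
The first alternative of the claim fails. So there is $j>m$ such that
$$\text{for all $y\in Y_j$ and all $x$, if $\Phi_e^{y_F}(x)$ halts, its value is }y(b)(x).\tag{8}$$

Suppose first that $b\in B$. By $(*)$, we can change $\pi\restriction B_j$ at the single position $x=L_{j+1}$, altering the value for $b$ and keeping the values for all $p\not\ge b$, to obtain some $y\in Y_j$. Then $y_F=\pi_F$ and $y(b)\ne\pi(b)$. This contradicts (8).

Suppose now that $b\in D$. Put
$$B'=B_j\cap{\downarrow}F,\qquad F'=(F\cup K_j)\cap D\cap{\downarrow}F .$$
Then $F\subseteq B'\cup F'$, and the equations (7) for $p\in B'$ involve only elements of $B'\cup F'$. We compute $\pi(b)$ from $\pi_{F'}$. Given $x$, search for finite strings, indexed by $B'$ and of a common length at least $L_{j+1}$, that

- agree with $\pi$ below $L_{j+1}$;
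- satisfy those equations at all remaining positions of the strings;
- make $\Phi_e$ halt on $x$ when they replace the reals $\pi(p)$, $p\in F\cap B$, in the oracle $\pi_F$.

The search succeeds, because long initial segments of the true reals qualify. By $(*)$, any strings found extend to a member of $Y_j$. By (8), the output is $\pi(b)(x)$. Hence $\pi(b)\le_T\pi_{F'}$. Since $b\notin{\downarrow}F'$, this contradicts (G2) for $D$. ∎

## 7. Borel order dimension

Kumar and Raghavan [5] showed that $\mathcal D$ has the largest order dimension among locally countable orders of size at most $\mathfrak c$. The last question of [7] asks whether the same holds for the Borel order dimension $\operatorname{odim}_B$. A positive answer follows quickly from [4]. So neither dimension detects the failure of universality in Theorem A.

**Proposition 7.1 (ZFC).** *For every locally countable Borel quasi order $(P,\le)$,*
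$$\operatorname{odim}_B(P,\le)\le\operatorname{odim}_B(2^\omega,\le_T).$$

*Proof.* We may assume that $P$ has more than one equivalence class. By [7, §2], $\operatorname{odim}_B(P,\le)$ is then the least number of Borel sets without directed cycles needed to cover the digraph
$$\mathcal A_P=\{(x,y):y\not\le x\},\qquad(x_0,y_0)\to(x_1,y_1)\iff y_0\le x_1 .$$
Order $2\times P$ by putting $(0,x)<(1,y)$ iff $x\le y$, with no other strict relations. This is a locally countable Borel partial order of height two. By [4], every such order has a Borel embedding $f$ into $(2^\omega,\le_T)$.

The map $(x,y)\mapsto(f(1,x),f(0,y))$ is a Borel digraph homomorphism from $\mathcal A_P$ to the corresponding digraph for $\le_T$. Preimages of Borel sets without directed cycles are again such sets, and the inequality follows. ∎

By Theorem B, any model in which Sacks's conjecture fails satisfies $\mathfrak d<\mathfrak c$. Our model has $\mathfrak c=\aleph_2$. We leave open whether the conjecture can fail with a larger continuum.

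## References

1. M. J. Groszek and T. A. Slaman, *Independence results on the global structure of the Turing degrees*, Trans. Amer. Math. Soc. 277 (1983), 579–588.
2. M. J. Groszek and T. A. Slaman, *A basis theorem for perfect sets*, Bull. Symbolic Logic 4 (1998), 204–209.
3. K. Higuchi, S. Lempp, D. Raghavan and F. Stephan, *On the order dimension of locally countable partial orderings*, arXiv:1902.06030.
4. K. Higuchi and P. Lutz, *A note on a conjecture of Sacks: it is harder to embed height three partial orders than height two partial orders*, arXiv:2309.01876.
5. A. Kumar and D. Raghavan, *Separating families and order dimension of Turing degrees*, Ann. Pure Appl. Logic 172 (2021).
6. P. Lutz and B. Siskind, *Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions*, arXiv:2305.19646.
7. D. Raghavan and M. Xiao, *Borel order dimension*, arXiv:2409.06516.
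8. G. E. Sacks, *On suborderings of degrees of recursive unsolvability*, Z. Math. Logik Grundlagen Math. 7 (1961), 46–56.
9. G. E. Sacks, *Degrees of Unsolvability*, Annals of Mathematics Studies 55, Princeton University Press, 1963.
10. R. A. Shore, *Conjectures and questions from Gerald Sacks's Degrees of Unsolvability*, Arch. Math. Logic 36 (1997).
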